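\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{mainthm}[subsubsection]{Main Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\numberwithin{equation}{section}

\newcommand{\nc}{\newcommand}
\nc{\ssec}{\subsection}
\nc{\sssec}{\subsubsection}
\nc{\on}{\operatorname}
\nc{\ul}{\underline}
\nc{\BC}{\mathbb C}
\nc{\cG}{{\check G}}
\nc{\LG}{{}^L\!G}
\nc{\fg}{\mathfrak g}
\nc{\fl}{\mathfrak l}
\nc{\fz}{\mathfrak z}
\nc{\CA}{\mathcal A}
\nc{\CG}{\mathcal G}
\nc{\CL}{\mathcal L}
\nc{\CO}{\mathcal O}
\nc{\CV}{\mathcal V}
\nc{\CW}{\mathcal W}
\nc{\CX}{\mathcal X}
\nc{\tX}{\widetilde{\mathcal X}}
\nc{\bB}{\mathbf B}
\nc{\bC}{\mathbf C}
\nc{\bD}{\mathbf D}
\nc{\bT}{\mathbf T}
\nc{\sP}{\mathsf P}
\nc{\LS}{\on{LS}}
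\nc{\LSi}{\on{LS}^{\on{irred}}}
\nc{\Bun}{\on{Bun}}
\nc{\Dm}{\on{D-mod}_{\frac12}}
\nc{\QCoh}{\on{QCoh}}
\nc{\Rep}{\on{Rep}}
\nc{\Hom}{\on{Hom}}
\nc{\End}{\on{End}}
\nc{\Spec}{\on{Spec}}
\nc{\Frac}{\on{Frac}}
\nc{\CT}{\on{CT}}
\nc{\SSu}{\on{SS}}
\nc{\Nilp}{\on{Nilp}}
\nc{\Vect}{\on{Vect}}

\begin{document}

\title[Geometric Langlands for ramified groups]{Geometric Langlands for ramified non-split groups:\\ irreducible local systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a non-split, simply connected, absolutely almost simple group over the function field of a complex curve of genus at least $2$. We allow the group to be ramified, and work with a special parahoric model $\CG$. We prove:

\noindent(i) Cuspidal D-modules on $\Bun_\CG$ admit a spectral decomposition over the stack of local systems for the $L$-group;

\noindent(ii) Over the irreducible locus, they are the modules over an Azumaya algebra;

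\noindent(iii) Every irreducible local system has exactly one simple holonomic Hecke eigensheaf.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

\ssec{What is proved here?}

\sssec{}

Fix a smooth projective connected complex curve $X$ of genus $g\geq 2$, with function field $K$. The papers \cite{GLC1,GLC2,GLC3,GLC4,GLC5} establish the geometric Langlands conjecture for \emph{constant} reductive groups on $X$.

Langlands' conjectures concern all reductive groups over $K$. Non-split groups, unitary groups for instance, enter even the theory of split groups, through endoscopy. Such a group is usually \emph{ramified}: it has no reductive model over $X$. This paper treats these groups over the locus of irreducible local systems.

\sssec{}

Let $G$ be a pinned, simply connected, almost simple group. Let $\Gamma\neq 1$ be a group of pinned automorphisms of $G$, and let $X'\to X$ be a connected $\Gamma$-cover, with arbitrary branching. These data define a group over $K$. We denote by $\CG$ its special parahoric model (Sect.~\ref{sss:model}), and put $Y:=\Bun_\CG$.

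Put $\LG:=\cG\rtimes\Gamma$. Let $\LS$ be the stack of $\Gamma$-equivariant de Rham $\cG$-local systems on $X'$ such that, at every ramification point, inertia acts by a conjugate of its pinned action. A local system is \emph{irreducible} if it has no horizontal equivariant reduction to a proper parabolic.

\begin{mainthm}\label{t:main}\hfill

\noindent{\em(a)} The Hecke action on $\Dm(Y)_{\on{cusp}}$ comes from an action of $\QCoh(\LS)$.

\noindent{\em(b)} There are an Azumaya algebra $\CA$ on $\LSi$ and a $\QCoh(\LSi)$-linear equivalence
$$\Dm(Y)_{\on{cusp}}\underset{\QCoh(\LS)}\otimes\QCoh(\LSi)\simeq \CA\on{-mod}(\QCoh(\LSi)).$$

\noindent{\em(c)} Every irreducible $\sigma$ has a Hecke eigensheaf $F_\sigma\neq 0$ such that any holonomic or cuspidal eigensheaf with eigenvalue $\sigma$ is the tensor product of $F_\sigma$ with a complex of vector spaces. The object $F_\sigma$ is a cuspidal regular holonomic D-module in degree $0$. Its support is all of $Y$, and its singular support is nilpotent.
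\end{mainthm}

\sssec{}

By Steinberg's theorem, every semi-simple group over $K$ is quasi-split. A simply connected one is therefore a product of Weil restrictions of split groups and of the groups above. So Theorem~\ref{t:main} and \cite{GLC5} together give existence and uniqueness of eigensheaves, for irreducible eigenvalues as above, for \emph{every} simply connected group over $K$.

The theorem is less than the full conjecture for $\CG$. We do not treat reducible local systems, and in particular we do not show that the whole cuspidal category lives over $\LSi$. We also do not show that $\CA$ is split, although we expect a Whittaker normalization to split it.

\ssec{How does the proof go?}

\sssec{}

The plan is borrowed from \cite{GLC4,GLC5}: encode the problem in an algebra on $\LSi$, prove that this algebra is self-dual, and then use the fundamental group of $\LSi$. The implementation is different. We use neither Whittaker coefficients nor the fundamental local equivalence, and we do not appeal to the conjecture for split groups.

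\sssec{}

In place of the Poincar\'e sheaf we take the $\delta$-sheaf at a very general point of $Y$. Its projection $\CW_\sigma$ to the category of $\sigma$-eigensheaves turns out to be both projective and injective. This is our version of ambidexterity. It makes $\CA_\sigma=\End(\CW_\sigma)$ a Frobenius algebra.

A Frobenius algebra has two bilinear forms: the given one and the trace form. The ratio of their determinants is a function on $\LSi$, and we show that it is a non-zero constant. Hence all the algebras $\CA_\sigma$ are semi-simple, and simple eigensheaves form a finite \'etale cover of $\LSi$.

\sssec{}

To find the degree of this cover, we use a feature of groups with outer automorphisms: their representations are generated by the minuscule ones. We localize minuscule Weyl modules at moving points. The spectrum of the quantum Hitchin Hamiltonians on such a localization is \emph{irreducible}, as one sees from symbols. Every sheet of the cover receives a map from one of these spectra, and a computation with fundamental groups then shows that the degree is $1$.

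\ssec{Relation to earlier work}

\sssec{}

The construction of eigensheaves by localization is due to Beilinson and Drinfeld \cite{BD1}; see \cite{FT} for its extension to the formal neighborhood of opers. Deducing the spectral action from localization is Gaitsgory's idea \cite{Ga2}. The local input at ramified points is Zhu's Satake equivalence \cite{Zh1}. Non-split orthogonal groups appear in Lysenko's work on periods \cite{Ly}. The later extensions of the conjecture to positive characteristic \cite{GR,OA1} and to irrational level \cite{OA2} concern constant groups.

\sssec{}

Several of our auxiliary statements are known for split groups, and we prove them in the generality needed. Lemma~\ref{l:SS} follows \cite{NY,AGKRRV}. For the preservation of nilpotence by constant terms, see \cite{FK}. Exactness results like Proposition~\ref{p:exact} are in \cite{Ga1,FR}. Proposition~\ref{p:delta} is modeled on \cite{Ga3,Ch}.

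\ssec{Contents}

\sssec{}

Sect.~\ref{s:setup} sets up the two stacks and the Hecke action. Sect.~\ref{s:eigen} shows that holonomic eigensheaves with irreducible eigenvalue are cuspidal and carry a t-structure. Sect.~\ref{s:loc} studies localization and proves Theorem~\ref{t:main}(a). Sect.~\ref{s:ambi} proves ambidexterity and semi-simplicity. Sect.~\ref{s:one} computes the degree and finishes the proof.

\sssec{Conventions}

Categories and functors are derived. A complex on $Y$ is called \emph{coherent} or \emph{holonomic} if on each quasi-compact open it is bounded with cohomologies of that kind. A \emph{constituent} is a simple subquotient of a cohomology. We write $\langle-\rangle$ for the cocomplete stable subcategory generated by a set of objects.

We often extend scalars to a field $\kappa\supset\BC$. Each argument involves only fields of cardinality at most that of $\BC$, so transcendental methods apply over $\overline\kappa$.

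The letter $O$ denotes a discrete valuation ring containing $\BC$. To \emph{enlarge} $O$ is to pass to a faithfully flat extension of the same kind. A \emph{lattice} in a holonomic module over $\Frac(O)$ is a coherent $O$-linear submodule that spans it. Two lattices are commensurable on each quasi-compact open. So if one has holonomic reduction, then their reductions have the same constituents.

\section{The two stacks and the Hecke action}\label{s:setup}

This section collects the geometry of $Y$ and $\LS$, and the formal properties of Hecke functors.

\ssec{The stack of bundles}

\sssec{}\label{sss:model}

Since $\Gamma\neq1$, the group $G$ is of type $A$, $D$ or $E_6$, of rank $r\geq2$. Let $S\subset X$ be the branch locus, and let $\gamma_s$ generate an inertia group at $s\in S$. Put $X^\circ:=X-S$, and let $\CX$ be the orbifold $X'/\Gamma$.

If $G$ is not of type $A_{2k}$, set $\CG:=(\on{Res}_{X'/X}G)^\Gamma$ and $\tX:=\CX$.

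In type $A_{2k}$ there are two classes of special parahorics at $s\in S$, and we take the one whose reductive quotient is symplectic. Its vertex is the translate of the pinned one by $\frac14(1^k,0,(-1)^k)$. In this case $\tX$ is obtained from $\CX$ by doubling the orders of the stabilizers.

In all cases $Y$ classifies torsors on $\tX$, of fixed local type, under the twist of $G$ by $X'$. So constructions with $G$-bundles, such as canonical reductions, can be performed on $Y$ by working equivariantly on a Galois cover. The stack $Y$ is smooth and connected \cite{He}.

\sssec{}

Let $\check Y$ be the stack of $\Gamma$-equivariant $\cG$-bundles on $X'$ of pinned local type. For a vector bundle $E$ on $\CX$ or $\tX$, Riemann--Roch reads
\begin{equation}\label{e:RR}
-\chi(E)=(g-1)\on{rk}(E)-\deg(E)+\on{age}(E),
\end{equation}
where the local term $\on{age}(E)$ is additive and non-negative. It shows that $Y$ and $\check Y$ have the same dimension,
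$$n=(g-1)\dim\fg+\tfrac12\sum_{s\in S}(\dim\fg-\dim\fg^{\gamma_s}).$$

\begin{lem}\label{l:dim}
For both $Y$ and $\check Y$, the pairs $(P,u)$ with $0\neq u\in H^0(\fg_P)$ form a stack of dimension $\leq n-2$, and the non-stable bundles have codimension $\geq2$. A general point of $\check Y$ has no automorphisms.
\end{lem}

\begin{proof}
The semi-simple part of $u$ has a constant conjugacy class, which depends on at most $r$ parameters. It reduces $P$ to a form of a Levi subgroup, with Lie algebra $\fl$. The nilpotent part gives a further reduction to its generic Jacobson--Morozov parabolic, and is a section of $\fl_{\geq2}$.

Deformations of these data are governed by the complex $\fl_{\geq0}\to\fl_{\geq2}$, whose differential is generically surjective. So they form a smooth stack of dimension $-\chi(\fl_0)-\chi(\fl_1)$. We have $\deg\fl_0=0$. Also $\deg\fl_1\geq0$, because $u$ embeds $\fl_{-1}=\fl_1^*$ into $\fl_1$.

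The rank of $\fl_0\oplus\fl_1$ is the dimension of the generic centralizer of $u$, and a non-zero adjoint orbit has dimension $\geq2r$. Thus \eqref{e:RR} bounds the total dimension by $n-2r+r\leq n-2$.

A non-stable bundle has a parabolic reduction whose nilradical $\mathfrak u$ has degree $\geq0$. By \eqref{e:RR}, such reductions form stacks of dimension $\leq n-(g-1)\dim\mathfrak u\leq n-2$.

Finally, a general bundle has a finite automorphism group. As $\cG$ is adjoint, an automorphism of finite order $>1$ gives a reduction to a reductive subgroup of smaller dimension. By \eqref{e:RR}, these reductions form stacks of dimension $<n$.
\end{proof}

\sssec{}

By the lemma, the part of $T^*Y$ lying over $\{H^0(\fg_P)\neq0\}$ has dimension $\leq2n-2$. Hence $T^*Y$ is an irreducible normal local complete intersection of dimension $2n$.

Let $\Nilp\subset T^*Y$ be the locus of nilpotent Higgs fields. Such a field lies in the nilradical of a Borel reduction, so it is conormal to the map from the stack of these reductions. As in \cite{Gi}, it follows that $\Nilp$ is isotropic.

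We fix a dense open $Y^\circ\subset Y$ with finite automorphism groups, over which $\Nilp$ is the zero section.

\ssec{The stack of local systems}

\sssec{}\label{sss:stable}

Irreducible local systems are stable points of the representation variety \cite{Ri}. So for irreducible $\sigma$, the local system $\check\fg_\sigma$ on $\CX$ is semi-simple and has no invariants. Moreover, for $\sigma\in\LSi(R)$ the graph $\Spec R\to\LS\times\Spec R$ is finite; properness can be checked analytically, on the Betti side.

The stack $\LSi$ is smooth and Deligne--Mumford, of dimension $2n$. We use its symplectic form to trivialize its canonical bundle.

\begin{cor}\label{c:LS}
The stack $\LS$ is a local complete intersection, and its reducible locus has codimension $\geq2$. The map $\LSi\to\check Y$ induces isomorphisms on $\pi_0$ and $\pi_1$. The generic points of $\LS$ have no automorphisms.
\end{cor}

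\begin{proof}
The non-empty fibers of $\LS\to\check Y$ are torsors under cotangent spaces. Over the stable locus they are all non-empty, and consist of irreducible local systems. By Lemma~\ref{l:dim}, the rest of $\LS$ has dimension $\leq2n-2$, whereas the virtual dimension is $2n$. Removing closed subsets of codimension $\geq 2$ from the smooth stacks $\LSi$ and $\check Y$ changes neither $\pi_0$ nor $\pi_1$.
\end{proof}

\ssec{Hecke functors}

\sssec{}

We work with D-modules twisted by the gerbe of square roots of the canonical bundle of $Y$. For our choice of $\CG$, the Picard group of every affine Grassmannian of $\CG$ is generated by a line bundle of central charge $1$; see \cite{Zh2}. So the normalized canonical bundle has a unique rigidified square root on the Beilinson--Drinfeld Grassmannian, and the untwisted Satake category acts. The twist plays no further role, and we suppress it.

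\sssec{}\label{sss:Satake}

By \cite{Zh1}, the Satake category at $s\in S$ is $\Rep(\cG^{\gamma_s})$. The nearby cycles functor along $X'$ has trivial monodromy, and is restriction from $\cG$ to $\cG^{\gamma_s}$.

So Satake sheaves extend over all of $X'$ and are ULA there. By convolution and $\Gamma$-equivariance, we obtain Hecke functors, compatible with fusion,
$$H_V:\Dm(Y)\to\Dm(Y\times\CX^I),\qquad V\in\Rep(\LG^I).$$

Inertia at $s$ acts on them through an element of $\cG\cdot\gamma_s$ that centralizes $\cG^{\gamma_s}$. This element is $\gamma_s$ itself, because $\cG$ is adjoint and $\cG^{\gamma_s}$ contains a principal $PGL_2$. For this reason local systems of other local types never occur as eigenvalues, and we discard those components of the moduli stack.

\sssec{}

Let $\bT$ be the Ran category that integrates the functors $H_V$ against D-modules on $\CX^I$. Here representations of $\Gamma$ act through the given cover $X'$. The tautological functor
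$$\on{Loc}:\bT\to\QCoh(\LS)$$
is monoidal, preserves compactness, and has a fully faithful right adjoint.

For a curve, the last property is proved in \cite[Appendix C]{GLC4}. The reason is formal and applies to $\CX$. The kernel of $\on{Loc}\circ\on{Loc}^R$ at $(\sigma_1,\sigma_2)$ is the chiral homology of the commutative algebra of functions on $\on{Isom}(\sigma_1,\sigma_2)$. That is the algebra of functions on horizontal isomorphisms \cite[Sect. 4.6]{BD2}, so the kernel is the structure sheaf of the diagonal.

Let $\bD\subset\Dm(Y)$ be the full subcategory of objects killed by $\ker(\on{Loc})$. It is closed under colimits, and $\QCoh(\LS)$ acts on it. For $\sigma\in\LS(R)$, the category of \emph{$\sigma$-eigensheaves} is
$$\bD_\sigma:=\bD\underset{\QCoh(\LS)}\otimes R\on{-mod}.$$
Let $\sigma^*$ be the left adjoint of the forgetful functor $\bD_\sigma\to\bD\otimes R$, and let $\sP_\sigma$ be the resulting monad.

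\begin{lem}\label{l:P}
Let $\sigma\in\LSi(R)$, with $R$ regular.

\noindent{\em(a)} The functor $\sigma^*[-2n]$ is right adjoint to the forgetful functor.

\noindent{\em(b)} The functor $\sP_\sigma$ preserves coherence. If $R$ is a field, it also preserves holonomicity and regular holonomicity.
\end{lem}

\begin{proof}
Point (a) is Grothendieck duality for the finite graph of $\sigma$.

The monad $\sP_\sigma$ is the action of the structure sheaf of this graph. That sheaf is perfect, so it is a retract of the image of a compact object of $\bT\otimes R$. Compact objects preserve coherence, since Satake sheaves are ULA and have proper support.

Over a field, $\sP_\sigma$ is also given by Beilinson's projector \cite{AGKRRV}. This is a colimit of Hecke functors integrated against local systems on $\CX^I$, and each of those preserves (regular) holonomicity.
\end{proof}

\section{Eigensheaves with irreducible eigenvalue}\label{s:eigen}

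In this section the field of scalars is algebraically closed. We prove three properties of holonomic eigensheaves: nilpotence, cuspidality, and stability under truncation.

\ssec{Singular support}

\sssec{}

The next lemma holds for $\CG$ and for its Levi subgroups. For a Higgs field $\varphi$ and $x\in X^\circ$, let $t$ be a representative in the Cartan subalgebra of the semi-simple part of $\varphi(x)$. The pairing of $t$ with a coweight is a covector at $x$; we fix its sign by the formula in the proof.

\begin{lem}\label{l:SS}
Let $F$ be holonomic.

\noindent{\em(a)} Suppose that $(\varphi',\xi)\in\SSu(H_VF)$, with $\xi\in T^*_xX^\circ$. Then $\varphi'$ has the same characteristic polynomial as some $\varphi\in\SSu(F)$, and $\xi=\langle\nu,t\rangle$ for a weight $\nu$ of $V$.

\noindent{\em(b)} Let $\varphi\in\SSu(F)$, and let $\lambda$ be a coweight with the same centralizer as $t$. Let $V^\lambda$ have extremal weight $\lambda$. Then $\SSu(H_{V^\lambda}F)$ contains a point $(\varphi',\langle\lambda,t\rangle)$, where $\varphi'$ has the same characteristic polynomial as $\varphi$.
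\end{lem}

\begin{proof}
Passing to de Rham complexes, we may work with constructible sheaves. Write $H_VF=p_*(q^*F\otimes\on{Sat}_V)$, with $p$ proper.

On the stratum of type $\nu$, a modification is locally given by $(z-x)^\nu$. Differentiating, we see that the conormal vectors to this stratum come from Higgs fields regular on both bundles. Their component along $X$ is, up to a universal sign,
$$\on{Res}_{z=x}\frac{\langle\nu,\varphi\rangle}{z-x}.$$
The standard estimate for a proper direct image gives (a).

For (b), conjugate $\varphi$ on the formal disc into the centralizer of $t$. Modifying the bundle $P$ by $\lambda$ gives a Higgs bundle $(P',\varphi')$. The point $P$ lies in the open orbit of the Schubert variety of $P'$. The vector field defined there by $\varphi'$ vanishes at $P$, and its linear part has eigenvalues $\alpha(t)$ with $\langle\alpha,\lambda\rangle\neq0$. These are non-zero. So $P$ is isolated among the points of the Schubert variety on which $\varphi'$ is regular.

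On a chart, choose a function $f$ with $df=(\varphi',\langle\lambda,t\rangle)$ at $(P',x)$ and with general quadratic part. Then the graph of $df$ meets the Lagrangian estimate from (a) in an isolated point. By the previous paragraph, our modification is an isolated characteristic point of $f\circ p$ for $q^*F\otimes\on{Sat}_{V^\lambda}$.

Vanishing cycles at an isolated characteristic point are non-zero, by t-exactness and the index formula. By properness, they form a direct summand of the vanishing cycles of $H_{V^\lambda}F$ for $f$.
\end{proof}

\sssec{}

By Lemma~\ref{l:SS}(b), a holonomic eigensheaf has nilpotent singular support.

Conversely, let $F$ be holonomic with $\SSu(F)\subset\Nilp$. By (a), $\SSu(H_VF)$ lies in $\Nilp\times\{0\}$ over $X^\circ$. It has no component over a point of $S$, because $H_VF$ is ULA over $X'$. So $H_VF$ is lisse along all of $\CX$.

\sssec{}\label{sss:blocks}

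The spectral decomposition theorem of \cite[Part II]{AGKRRV} says that a lisse Hecke action comes from an action of $\QCoh$ of the stack of local systems with restricted variation. We apply it to $\LG$ and to lisse sheaves on $\CX$. The restricted stack is the disjoint union of the completions of $\LS$ along the loci of fixed semi-simplification.

Hence ind-holonomic complexes with nilpotent singular support belong to $\bD$. Their category is a direct sum of blocks $\bB_\sigma$, indexed by semi-simple local systems. We will use three consequences.

\begin{itemize}
\item Each $\bB_\sigma$, being a direct summand, is closed under truncations and subquotients.
\item The blocks are separated by excursion operators. So the block of an object is determined by the Hecke action over any dense open subset of $\CX$.
\item If $\sigma$ is irreducible, then $\bB_\sigma$ lives over a formal neighborhood of $\on{pt}/\on{Aut}(\sigma)$. In particular, $M\in\langle\sP_\sigma M\rangle$ for $M\in\bB_\sigma$.
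\end{itemize}

\ssec{Cuspidality}

\sssec{}\label{sss:CT}

For a proper $\Gamma$-stable parabolic $Q$ with Levi quotient $L$, let $\CT$ be $!$-pullback to $\Bun_Q$ followed by $*$-pushforward to $\Bun_L$. The category $\bC:=\Dm(Y)_{\on{cusp}}$ is the common kernel of these functors.

Stratify the modifications of a $Q$-bundle by the degree of the induced modification of the $L$-bundle. This gives a finite filtration on $\CT\circ H_V$ whose pieces factor through $\CT$. So $\bC$ is stable under Hecke functors. Over $X^\circ$, the compatibility of the Satake equivalence with constant terms (\cite[Sect. 5.3]{BD1}, \cite{MV}) gives
\begin{equation}\label{e:MV}
\on{gr}(\CT\circ H_V)\simeq H^L_{V}\circ\CT,
\end{equation}
with the usual normalizing shift on each component of $\Bun_L$. For several distinct points, this is equivariant under permutations.

\sssec{}\label{sss:U0}

Objects of $\bC$ are $*$-extended from a fixed quasi-compact open $U_0\subset Y$, by the argument of \cite{DG}. Indeed, on all but finitely many Harder--Narasimhan strata, the canonical reduction is contained in a maximal parabolic $Q$ whose nilradical has no $H^1$. Such a stratum is a unipotent gerbe over its image in $\Bun_L$, so $\CT$ detects the $!$-restriction to it.

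\begin{prop}\label{p:cusp}
If $\sigma$ is irreducible, then $\bB_\sigma\subset\bC$.
\end{prop}

\begin{proof}
By Sect.~\ref{sss:blocks} and Lemma~\ref{l:P}, it suffices to treat a holonomic eigensheaf $N$. Let $F$ be the de Rham complex of $\CT(N)$, and suppose that $F\neq0$.

We first show that $F$ has nilpotent singular support. Otherwise, choose $\varphi\in\SSu(F)$ and $x\in X^\circ$ with $t\neq0$. Take a general $c\in\BC$, and a coweight $\lambda$ in the same facet, for $G$, as $\on{Re}(ct)$. Among the weights of $V^\lambda\in\Rep(\cG)$, the function $\on{Re}\langle-,ct\rangle$ has a positive maximum, attained only at $\lambda$.

By Lemma~\ref{l:SS} for $L$, some covector $(\varphi',\langle\lambda,t\rangle)$ lies in the singular support of exactly one graded piece of \eqref{e:MV}. So it lies in the singular support of $F\boxtimes V^\lambda_\sigma$. This is impossible, since $\langle\lambda,t\rangle\neq0$.

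Thus the Hecke action of $L$ on $F$ is locally constant along $X^\circ$, and $F$ decomposes spectrally over the Betti stack of ${}^L\!L$-local systems on $X^\circ$, as in \cite{NY}. After extending coefficients, we can find an eigen-object $E$, with some eigenvalue $\sigma_L$, such that $\mathcal N:=\Hom(E,F)\neq0$.

Apply $\Hom(E,-)$ to \eqref{e:MV}, with $V=\check\fg$ at $m$ points. We obtain an $S_m$-equivariant filtration on $\mathcal N\otimes V_\sigma^{\boxtimes m}$ with associated graded $\mathcal N\otimes V_{\sigma_L}^{\boxtimes m}$. So every equivariant constituent of $V_\sigma^{\boxtimes m}$ occurs in $V_{\sigma_L}^{\boxtimes m}$.

Now an irreducible local system $I$ has multiplicity $\geq m$ in a local system $J$ exactly when $I^{\boxtimes m}\otimes\on{sign}$ occurs in $J^{\boxtimes m}$. Hence all multiplicities in $V_\sigma$ are bounded by those in $V_{\sigma_L}$. The ranks agree, so the semi-simplifications agree. But $\check\fg_{\sigma_L}$ has a trivial constituent, coming from $Z(\check L)^\Gamma$. This contradicts Sect.~\ref{sss:stable}.
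\end{proof}

In particular, every simple object of $\bB_\sigma$ is non-zero on $U_0$. So holonomic modules in $\bB_\sigma$ have finite length.

\ssec{Exactness}

\begin{prop}\label{p:exact}
Let $\sigma$ be irreducible, and let $x\in X^\circ$.

\noindent{\em(a)} The functors $H_{V,x}$ are t-exact on $\bB_\sigma$ and preserve semi-simplicity.

\noindent{\em(b)} Holonomic $\sigma$-eigensheaves have a t-structure for which the forgetful functor is t-exact.

\noindent{\em(c)} Every simple object of $\bB_\sigma$ is a constituent of a simple eigensheaf. If an eigensheaf shares one constituent with a simple eigensheaf $N$, then it has all the constituents of $N$.
\end{prop}

\begin{proof}
Since $\on{Aut}(\sigma)$ is finite, its classifying stack has a formal neighborhood with only finitely many indecomposable vector bundles. So the amplitude of $H_{V,x}$ on $\bB_\sigma$ is bounded independently of $V$.

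The decomposition and hard Lefschetz theorems hold for projective direct images of simple holonomic modules \cite{Mo}. So for $M$ simple, $H_{V,x}M$ is a sum of shifts $M'[i]$ of simple modules, symmetric under $i\mapsto-i$. Let $a(M)\geq0$ be the largest shift that occurs for any $V$, and let $M'[a(M)]$ be a summand of $H_{V,x}M$.

Composing Hecke functors gives $a(M)\geq a(M)+a(M')$. So $a(M')=0$, and $H_{V^*,x}M'$ is in degree $0$. By adjunction there is a non-zero map $H_{V^*,x}M'[a(M)]\to M$. Hence $a(M)=0$, which proves (a).

It follows that the monad $\sP_\sigma$ is right t-exact on $\bB_\sigma$. This gives (b).

The first claim of (c) follows from $M\in\langle\sP_\sigma M\rangle$. For the second, call two simple modules equivalent if one is a summand of a Hecke translate of the other. By (a) and adjunction, this is an equivalence relation, and the constituents of any eigensheaf form a union of classes. If $M$ is a simple submodule of a simple eigensheaf $N$, then $H^0(\sP_\sigma M)\to N$ is surjective. So the constituents of $N$ form one class.
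\end{proof}

\section{Localization of minuscule Weyl modules}\label{s:loc}

In this section we construct holonomic modules that generate all cuspidal objects, and we show that their generic members are as simple as possible.

\ssec{The modules}

\sssec{}

Let $\ul\lambda=(\lambda_1,\dots,\lambda_m)$ be a list of minuscule dominant weights of $G$. Let $x_1,\dots,x_m$ be points of $X'\times_\CX\tX$, with values in a field or a discrete valuation ring $R$. They may collide or meet $S$. Put
$$\CV_{\ul x}:=\bigotimes_iV^{\lambda_i}_{P,x_i},\qquad \CL_{\ul x}:=D_{\frac12}\otimes_{\CO_Y}\CV_{\ul x},$$
where $D_{\frac12}$ is the module of twisted differential operators.

As $T^*Y$ has dimension $2n$, the object $\CL_{\ul x}$ is in degree $0$, and its order filtration has associated graded $\CO_{T^*Y}\otimes\CV_{\ul x}$; see \cite[Sect. 1]{BD1}.

\sssec{}\label{sss:BD}

The module $\CL_{\ul x}$ is the localization, at the critical level, of Weyl modules at the $x_i$ and vacuum modules elsewhere. We recall how the Feigin--Frenkel center acts on it. The local statements are in \cite[Sects. 2, 3, 5]{BD1} and \cite{Fr}. Coinvariants on orbifold curves are treated in \cite{FS}.

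\smallskip

\noindent(L1) Inserting central fields at a moving point gives a $\cG$-oper $\chi$ on $X'$, away from the preimages of $S$ and the orbits of the $x_i$. Its coefficients generate a commutative $R$-algebra $\fz\subset\End(\CL_{\ul x})$. Its Laurent expansion at any point is given by the action of the center on the module placed there. It is $\Gamma$-invariant, because the identification of the center with functions on opers is functorial in $G$.

\smallskip

\noindent(L2) The coefficients of the $d$-differentials in $\chi$ have order $\leq d$. Their symbols of order $d$ are the classical Hitchin functions.

\smallskip

\noindent(L3) On the domain of $\chi$, we have $H_V\CL_{\ul x}\simeq\CL_{\ul x}\otimes_\fz V_\chi$, compatibly with tensor products and with $\Gamma$. This is the localization of the local isomorphism of \cite[Sect. 5.4]{BD1}, which identifies the sections of $\on{Sat}_V$ on the affine Grassmannian with the vacuum module tensored over the center with $V_\chi$.

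\smallskip

\noindent(L4) Suppose that the $x_i$ have distinct images in $X^\circ$. Then $\chi$ has a regular singularity at $x_i$, whose residue is the infinitesimal character of $V^{\lambda_i}$. Up to a constant, the Sugawara operator $L_{-1}$ at $x_i$ acts on $V^{\lambda_i}$ as $\sum_aJ^a_{-1}J_{a,0}$. So it gives an element of $\fz$ of order $1$, whose symbol is $\varphi(x_i)$ acting on $V^{\lambda_i}$.

At a point over $S$, positive modes kill the twisted vacuum vector, and zero modes multiply it by scalars. So $\chi$ has a regular singularity there too, with a residue independent of $\ul\lambda$ and $\ul x$.

\sssec{}\label{sss:Lb}

The Hitchin functions Poisson commute, so they generate a graded ring of dimension $\leq n$. Their zero locus $\Nilp$ has codimension $\geq n$. Hence a homogeneous system of parameters of this ring has length $n$, and is a regular sequence on $T^*Y$.

Choose a point $y\in X'(\BC)$ in the domain of $\chi$. Using Taylor coefficients at $y$, lift these parameters to $h_1,\dots,h_n\in\fz$. For $\beta\in R^n$ and $b=(\ul x,\beta)$, let $\CL_b$ be the Koszul complex of the elements $h_j-\beta_j$ on $\CL_{\ul x}$.

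Passing to the associated graded, we see that $\CL_b$ is an $R$-flat module in degree $0$, with relative characteristic variety in $\Nilp$. In particular, it is $\CO$-coherent on $Y^\circ\times\Spec R$. If $R$ is a field, it is holonomic.

\ssec{The spectral action}

\begin{prop}\label{p:gen}
Any object $*$-extended from a quasi-compact open of $Y$ lies in the subcategory generated by the modules $\CL_b$, for all $\ul\lambda$ and all field-valued $b$.
\end{prop}

Here the $\CL_b$ are regarded as modules over the ground field, which may be any $\kappa$. They belong to $\bD$ by Sect.~\ref{sss:blocks}. So the proposition and Sect.~\ref{sss:U0} give $\bC\subset\bD$, \emph{which proves Theorem~\ref{t:main}(a)}.

\begin{proof}
The objects in question are generated by the D-modules induced from $f_*\CO_T$, for maps $f:T\to Y$ with $T$ affine. Let $P_T$ be the corresponding torsor.

The fiber of $f$ over $P$ is the scheme of sections of the smooth affine $X$-scheme $\on{Isom}(P_T,P)$. By \cite[Sect. 4.6]{BD2}, $f_*\CO_T$ is the chiral homology of the algebra of functions on its jets. Stratify the powers of $X$, and build quasi-coherent sheaves on the strata from residue fields. We see that $f_*\CO_T$ is generated by the bundles attached to representations of $\prod_i\CG(\widehat\CO_{x_i})$, for field-valued points $x_i$.

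Irreducible representations factor through the reductive quotients, which are subgroups of $G$. The sum of the minuscule representations of $G$ is faithful and self-dual. So each irreducible representation is a summand of a tensor product of minuscule ones.

Finally, a complex over a polynomial ring is generated by its fibers at prime ideals. Applying this to the action of the $h_j$, we obtain $\CL_{\ul x}\in\langle\CL_b\rangle$.
\end{proof}

\ssec{Generic modules}

\begin{lem}\label{l:mon}
Let $k$ be algebraically closed, and let $x_1,\dots,x_m\in X'(k)$ have distinct images in $X^\circ$. The cover of $T^*Y_k$ that diagonalizes $\varphi(x_1),\dots,\varphi(x_m)$ has monodromy group $W^m$, where $W$ is the Weyl group.
\end{lem}

\begin{proof}
Since $T^*Y$ is normal, it suffices to check this on a subfamily. Let $(e,h,f)$ be the $\Gamma$-fixed principal triple, and consider the bundle $\rho(\omega_X)$. The part of $\fg^e$ of exponent $d-1$ defines a flat bundle $E_d$ on $\CX$, with finite monodromy. Take the Higgs fields
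$$f+\sum_du_d,\qquad u_d\in H^0(\CX,E_d\otimes\omega_X^{d-1}\otimes\omega_\CX).$$
In type $A_{2k}$ they are still integral at our vertex, because the translation in Sect.~\ref{sss:model} is dominant and is $<1$ on the simple roots.

By Serre duality, each space of sections $u_d$ surjects onto the fiber at $x_i$. For $d\geq3$ it surjects onto the sum of the fibers at $x_i$ and $x_j$, for $i\neq j$.

So evaluation at $x_i$ is a linear surjection onto the Kostant slice. Hence the monodromy surjects onto the $i$-th copy of $W$, and the preimage $\Delta_i$ of the discriminant is an integral divisor. The $\Delta_i$ are distinct, because the discriminant depends on the invariant of top degree, and that degree is $\geq3$.

Inertia along $\Delta_i$ is therefore a reflection in the $i$-th factor alone. Its conjugates generate that factor.
\end{proof}

\sssec{}

Put $X_\lambda:=X'/\on{Stab}_\Gamma(\lambda)$. Let $k_0$ be the function field of $\prod_iX_{\lambda_i}$. Taking $\ul x$ generic, we obtain a module $\CL$ and an algebra $\fz$, both defined over $k_0$. Put
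$$\CL_{\on{gen}}:=\CL\otimes_{k_0[h]}k_0(h).$$

\begin{prop}\label{p:simple}
The ring $\fz$ is a domain, and $\CL_{\on{gen}}$ is a simple D-module over the field $\Frac(\fz)$, which is finite over $k_0(h)$. All this remains true if $k_0$ is replaced by its algebraic closure.
\end{prop}

\begin{proof}
We work over $k=\overline{k_0}$. The weights of $V^{\lambda_i}$ form one Weyl orbit. So by Lemma~\ref{l:mon}, the operators $\varphi(x_i)$ generate a \emph{field} of degree $\on{rk}\CV_{\ul x}$ over $k(T^*Y)$. The generic fiber of $\on{gr}\CL$ is a line over this field.

By (L4), symbols of elements of $\fz$ commute with this field, and so lie in it. Hence $\on{gr}\fz$ and $\fz$ are domains. The algebra $\fz\otimes_{k[h]}k(h)$ acts faithfully on the holonomic module $\CL_{\on{gen}}$, even after restriction to a chart. So it is finite over $k(h)$, and equals $\Frac(\fz)$.

Let $Q$ be the quotient of $\CL$ by a non-zero $\fz$-stable submodule. The associated graded of that submodule is torsion-free and stable under the $\varphi(x_i)$, so it has full rank. Thus, on a smooth affine chart of dimension $d$, the Gelfand--Kirillov dimension of $Q$ is $<d+n$.

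This dimension does not change if we adjoin the endomorphisms $h_j$ to the ring of differential operators. If $Q\otimes_{k[h]}k(h)$ were non-zero on the chart, its dimension over $k(h)$ would be $\geq d$, by Bernstein's inequality. Then $Q$ would have dimension $\geq d+n$ over $k$. So $Q\otimes_{k[h]}k(h)=0$.
\end{proof}

\sssec{}\label{sss:Z}

Take the center of the endomorphism algebra of $\CL_{\on{gen}}$ over $\Frac(\fz)$. It is the function field of a variety $Z_{\ul\lambda}$. By Proposition~\ref{p:simple}, the map
$$Z_{\ul\lambda}\to\prod_iX_{\lambda_i}$$
has a geometrically irreducible generic fiber.

At a geometric generic point $z$ of $Z_{\ul\lambda}$, the module $\CL_{\on{gen}}$ is a multiple of a simple holonomic module $M_z$. We call $M_z$ a \emph{generic module of type $\ul\lambda$}. It has full support and nilpotent singular support.

Its Hecke translates are lisse along $\CX$. So by (L3), the local system of $\chi$ extends to a point $\sigma(z)$ of $\LS$. After shrinking $Z_{\ul\lambda}$, we obtain a map $Z_{\ul\lambda}\to\LS$.

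\begin{lem}\label{l:irred}
The local system $\sigma(z)$ is irreducible.
\end{lem}

\begin{proof}
Since $\on{gr}\fz$ is a domain, the order filtration defines a valuation on $\Frac(\fz)$. Extend it to the algebraic closure, and choose $\hbar$ of order $-1$. By (L2), rescaling $\chi$ by $\hbar$ gives an integral $\hbar$-connection. Its reduction is the Kostant Higgs field with the generic characteristic polynomial of $T^*Y$.

Flag varieties are proper. So a horizontal parabolic reduction of $\chi$ would specialize to a rational parabolic reduction preserved by this Higgs field. That reduction would be defined over one finite extension of $k(T^*Y)$. Over that extension, the monodromy at any number of general points of $X'$ would lie in a product of proper subgroups of $W$. For many points, this contradicts Lemma~\ref{l:mon}.
\end{proof}

\ssec{Specialization}

\begin{lem}\label{l:spec}\hfill

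\noindent{\em(a)} Let $\sigma\in\LSi$ and $b$ be defined over an algebraically closed field, and let $M\in\bB_\sigma$ be a constituent of $\CL_b$. Then $M$ occurs in the reduction of a lattice in a generic module $M_z$ of the same type, over a ring $O$. Moreover, $\sigma(z)$ extends to an $O$-point of $\LSi$ with special fiber $\sigma$.

\noindent{\em(b)} Let $M_z$ be a generic module over $\Frac(O)$, and suppose that $\sigma(z)$ extends to an $O$-point of $\LSi$. Then, after enlarging $O$, the module $M_z$ has a lattice that is $\CO$-coherent on $Y^\circ\times\Spec O$.
\end{lem}

\begin{proof}
(a) Lift $b$ to an $O$-point that is generic over $\Frac(O)$. After a finite extension of $O$, the lifted module has a filtration by lattices in generic modules. The reduction of one of them, say a lattice in $M_z$, has $M$ as a constituent.

The algebra $\fz$ acts on this lattice by scalars, which must lie in $O$. So the oper $\chi(z)$ is defined over $O$. Together with $\sigma(z)$, it gives an equivariant bundle with connection on $X'\times\Spec O$ minus finitely many closed points. It extends across them, since this surface is regular.

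The reduction of the lattice lies in a generalized eigenspace of $\fz$ on $\CL_b$. By (L3) and Sect.~\ref{sss:blocks}, it belongs to the block of the special fiber of our extension. Hence that special fiber is $\sigma$.

(b) After enlarging $O$, the points $x_i$ extend over it. The Borel reduction of $\chi(z)$ extends over $X'\times\Spec O$, away from finitely many closed points. On the special fiber it is generically non-degenerate, since otherwise a proper parabolic reduction would be horizontal.

So for general $y$, the Taylor coefficients of $\chi(z)$ at $y$ lie in $O$. The values of the $h_j$ then define an $O$-point $b$. The image of $\CL_b$ in $M_z$ is the required lattice, by Sect.~\ref{sss:Lb}.
\end{proof}

\section{Ambidexterity and semi-simplicity}\label{s:ambi}

We now introduce the algebra $\CA$ and show that its fibers are semi-simple. We write $\bC_\sigma\subset\bD_\sigma$ for the category of cuspidal eigensheaves.

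\ssec{The two $\delta$-sheaves}

\sssec{}

For a point $P\in Y^\circ(\BC)$, let $\delta_!$ and $\delta_*$ be the two direct images of $\BC$ along $P:\on{pt}\to Y$. Both are regular holonomic. They differ because $P$ is not closed in $Y$. By Proposition~\ref{p:gen}, $\delta_*\in\bD$.

\begin{prop}\label{p:delta}
For very general $P$, the map $\Hom(\delta_*,N)\to\Hom(\delta_!,N)$ is an isomorphism for all $N\in\bC$.
\end{prop}

\begin{proof}
We use Drinfeld's compactification of the diagonal \cite{Sch}, formed equivariantly. Let $\overline Y$ classify two torsors and a generically non-degenerate section of the associated Vinberg semigroup, modulo the torus $T^\Gamma$. The image of this section in $\mathbb A^r$ is a constant $\Gamma$-fixed vector $v$. The diagonal $\Delta$ factors as
$$Y\overset{\nu}\longrightarrow Y\times(\on{pt}/Z(G)^\Gamma)\overset{j}\longrightarrow\overline Y\longrightarrow Y\times Y,$$
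where the maps are finite \'etale, open and proper, respectively.

The boundary is stratified by stacks of the form $\Bun_Q\times_{\Bun_L}\mathcal S$, with $Q$ proper. On such a stratum, the first projection to $Y$ factors through $\Bun_Q$, and the second through $\mathcal S$. We claim that the $*$-restriction of $j_*\nu_*\BC$ to a stratum is pulled back from $\mathcal S$.

Work on the open substack where the section is non-degenerate at a given $y\in X^\circ$; these open substacks cover $\overline Y$. Trivialize the two torsors on the formal disc at $y$ so that the section becomes the canonical element $s(v)$.

For $u$ in the maximal unipotent subgroup, we have $u\cdot s(v)=s(v)\cdot u_v$, where $u_v$ is obtained by multiplying each root coordinate by $v^\alpha$. So loops $u$ at $y$ act on the space of trivialized data, by regluing the two torsors with $u$ and $u_v$. This action is compatible with $j\circ\nu$. Hence $j_*\nu_*\BC$ is equivariant for it.

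On the stratum, $u_v=1$ for $u$ in the unipotent radical of $Q$. Regluing by such loops is transitive on the fibers of $\Bun_Q\to\Bun_L$, which are quotients of affine spaces by unipotent groups. This proves the claim.

Now let $C$ be the $*$-restriction of $\on{Cone}(\Delta_!\BC\to\Delta_*\BC)$ to $Y\times\{P\}$. It is built from $!$-direct images from strata of sheaves pulled back from $\mathcal S$. By adjunction and base change, $\Hom(C,N)=0$ for cuspidal $N$.

For very general $P$, the $*$- and $!$-restrictions of $\Delta_*\BC$ to $Y\times\{P\}$ agree up to shift. Then $C=\on{Cone}(\delta_!\to\delta_*)$.
\end{proof}

We fix such a point $P$, and write $N_P$ for the $\CO$-module fiber of $N$ at $P$.

\ssec{Ambidexterity}

\sssec{}

For $\sigma\in\LSi(R)$, with $R$ a regular ring as in Lemma~\ref{l:P}, put
$$\CW_\sigma:=\sigma^*(\delta_*)[-n]\in\bD_\sigma,\qquad \CA_\sigma:=\End_{\bD_\sigma}(\CW_\sigma)^{\on{op}}.$$

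\begin{thm}\label{t:ambi}\hfill

\noindent{\em(a)} The object $\CW_\sigma$ is coherent and cuspidal, and $\Hom_{\bD_\sigma}(\CW_\sigma,N)\simeq N_P$ for $N\in\bC_\sigma$.

\noindent{\em(b)} If $N\in\bD_\sigma$ is $\CO$-coherent on $Y^\circ\times\Spec R$, then $\Hom_{\bD_\sigma}(N,\CW_\sigma)\simeq\Hom_R(N_P,R)$.

\noindent{\em(c)} If $R$ is a field or a discrete valuation ring, then $\CW_\sigma$ is an $R$-flat module in degree $0$.

\noindent The isomorphisms are natural in $N$ and compatible with base change in $R$.
\end{thm}

\begin{proof}
By Lemma~\ref{l:P}(b), $\CW_\sigma$ is coherent, and its fibers over fields are holonomic eigensheaves. They are cuspidal by Proposition~\ref{p:cusp}, and hence so is $\CW_\sigma$. By Proposition~\ref{p:delta},
$$\Hom_{\bD_\sigma}(\CW_\sigma,N)\simeq\Hom(\delta_*,N)[n]\simeq\Hom(\delta_!,N)[n]\simeq N_P.$$

By Lemma~\ref{l:P}(a),
$$\Hom_{\bD_\sigma}(N,\CW_\sigma)\simeq\Hom(N,\delta_*\otimes R)[n].$$
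The right side can be computed on $Y^\circ$, where $N$ is lisse. It equals $\Hom_R(N_P,R)$.

For (c), first let $R$ be an algebraically closed field. Holonomic eigensheaves are lisse on $Y^\circ$, so $N\mapsto N_P$ is t-exact for the t-structure of Proposition~\ref{p:exact}. By (a), $\CW_\sigma$ has no non-zero maps to objects in positive degrees. By (b), it has none from objects in negative degrees. So it is in degree $0$.

Over a discrete valuation ring, both fibers are thus in degree $0$. A cohomology in any other degree is coherent, torsion and divisible, hence zero. The cohomology in degree $0$ has no torsion, as the special fiber has no $H^{-1}$.
\end{proof}

In particular, $\CA_\sigma\simeq(\CW_\sigma)_P$ commutes with base change. These algebras therefore define an algebra $\CA\in\QCoh(\LSi)$.

\ssec{Constituents}

\begin{prop}\label{p:const}
Let $\sigma$ be a geometric point of $\LSi$.

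\noindent{\em(a)} Over any algebraically closed extension of scalars, each constituent of $\CL_b$ that lies in $\bB_\sigma$ is a constituent of $\CW_\sigma$.

\noindent{\em(b)} The cohomologies of any object of $\bC_\sigma$ are unions of finite length modules, whose constituents arise as in {\em(a)}.

\noindent{\em(c)} Suppose that $\sigma$ lies over a generic point of $\LS$. Then a constituent of $\CL_b$ as in {\em(a)} becomes, after extension of scalars, a generic module of the same type as $\CL_b$.
\end{prop}

\begin{proof}
A generic module $M_z$ is a constituent of a simple eigensheaf $N$, by Proposition~\ref{p:exact}(c). It has full support, so $N_P\neq0$, and $N$ is a quotient of $\CW_{\sigma(z)}$.

Take $M$, $M_z$ and $\sigma_O\in\LSi(O)$ as in Lemma~\ref{l:spec}(a). By Theorem~\ref{t:ambi}(c), some lattice in $M_z$ is a subquotient of $\CW_{\sigma_O}$, cut out by saturated submodules. Reducing gives (a).

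For (c), we may take $O$ strictly henselian. Let $F$ be the function field of the component of $\LS$. The map $\sigma_O$ factors through $\Spec F$, and hence through $\Spec\overline F$. Being a constituent of $\CW$, the module $M_z$ is obtained by extension of scalars from a simple module $M_0$ over $\overline F$. Using the lattice $M_0\otimes O$, we see that $M$ also comes from $M_0$.

For (b), Proposition~\ref{p:gen} shows that any object of $\bC_\sigma$ is generated by the objects $\sP_\sigma\CL_b$. Now $\sP_\sigma$ kills the other blocks, and acts on $\bB_\sigma$ by a finite complex of summands of Hecke functors. By (L3), a Hecke functor at a general point takes $\CL_b$ to a sum of copies of itself. So all constituents of $\sP_\sigma\CL_b$ are as in (a). In particular, they are defined over the field of $\sigma$. The property in (b) is preserved by sums and cones.
\end{proof}

\ssec{The discriminant}

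\sssec{}

Fix a component of $\LS$, with generic point $\eta=\Spec F$. Call $\sigma\in\LSi(O)$ \emph{dominant} if its generic point maps to $\eta$. Every geometric point of $\LSi$ on this component is the special fiber of a dominant point.

\begin{thm}\label{t:sep}
For dominant $\sigma\in\LSi(O)$, the algebra $\CA_\sigma$ is finite free and separable over $O$.
\end{thm}

If $\CW_\eta=0$, then $\CW_\sigma=0$ by flatness. So assume that $\CW_\eta\neq0$. The proof has three steps.

\sssec{Finiteness}

By Proposition~\ref{p:const}(b,c), after enlarging $O$, all constituents of the generic fiber of $\CW_\sigma$ are generic modules. By Lemma~\ref{l:spec}(b), they have lattices that are $\CO$-coherent on $Y^\circ\times\Spec O$. The module $\CW_\sigma$ is an iterated extension of lattices commensurable with these, so it is $\CO$-coherent there as well. This property descends to the original ring.

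Thus $\CA_\sigma=(\CW_\sigma)_P$ is finite over $O$. It is free, since both its derived fibers are in degree $0$. Theorem~\ref{t:ambi}(a,b), applied to $N=\CW_\sigma$, gives a perfect pairing
\begin{equation}\label{e:Frob}
\CA_\sigma\otimes_O\CA_\sigma\to O.
\end{equation}
By naturality in $N$, it makes $\CA_\sigma$ a Frobenius algebra. Likewise, $\CA_\eta$ is a Frobenius algebra over $F$.

\sssec{The generic fiber}

We claim that $\CA_\eta$ is semi-simple.

By Proposition~\ref{p:const}, all constituents of objects of $\bC_\eta$ have full support. So the fiber at $P$ is conservative and exact on them, and identifies $\bC_\eta$ with $\CA_\eta\on{-mod}$. By Corollary~\ref{c:LS}, $\eta$ is an intersection of open substacks of $\LS$. Hence $\bC_\eta$ is a \emph{full} subcategory of $\Dm(Y)$.

Each simple object $M$ of $\bC_\eta$ comes from a generic module of some type $\ul\lambda$. Regard the corresponding $\CL_{\on{gen}}$ as a D-module over $\BC$. It lies in $\bC_\eta$, and is a direct sum of copies of $M$.

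On the other hand, $\CL_{\on{gen}}$ is a localization, over a polynomial ring, of a module induced from a flat quasi-coherent sheaf. Objects of $\bC$ are $*$-extended from $U_0$, which has finite quasi-coherent cohomological dimension. So $\on{Ext}^i(\CL_{\on{gen}},N)=0$ for $i\gg0$ and all modules $N\in\bC_\eta$.

Thus every simple $\CA_\eta$-module has finite projective dimension. Over a Frobenius algebra, such a module is projective. This proves the claim.

\sssec{The special fiber}

Let $d\in F$ be the determinant of the trace form of $\CA_\eta$, divided by the determinant of its Frobenius form in the same basis. By the previous step, $d\neq0$.

Since \eqref{e:Frob} is perfect and compatible with base change, $d\in O$ for every dominant $\sigma$. So $d$ is regular on the irreducible locus of our component. By Corollary~\ref{c:LS}, it extends to the whole component, and then by zero to $\LS$.

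Now $d$ acts on $\delta_*\in\bD$, whose endomorphism algebra is finite-dimensional. So this action satisfies a non-zero polynomial equation over $\BC$. The same equation holds on $\CW_\eta\neq0$, where $d$ acts as an element of $F$. Hence $d\in\BC^\times$.

The trace form of $\CA_\sigma$ is therefore perfect over $O$, and $\CA_\sigma$ is separable.

\qed[Theorem~\ref{t:sep}]

\begin{cor}\label{c:fiber}
For every geometric point $\sigma$ of $\LSi$, the algebra $\CA_\sigma$ is semi-simple and $\bC_\sigma\simeq\CA_\sigma\on{-mod}$. The number and the sizes of the simple factors of $\CA_\sigma$ are constant on each component.
\end{cor}

\begin{proof}
Given Theorem~\ref{t:sep}, it remains to show that the fiber at $P$ is conservative on $\bC_\sigma$.

Let $N$ be a simple quotient of the eigensheaf $\CW_\sigma$. Then $N_P\neq0$, so $N$ also embeds in $\CW_\sigma$, by Theorem~\ref{t:ambi}(b). Thus $N$ is the image of an endomorphism. As $\CA_\sigma$ is semi-simple, $N$ is a direct summand. So $\CW_\sigma$ is a sum of simple eigensheaves, each with a constituent of full support.

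A non-zero object of $\bC_\sigma$ shares a constituent with one of them, by Proposition~\ref{p:const}. By Proposition~\ref{p:exact}(c), it has a constituent of full support.
\end{proof}

\section{Multiplicity one}\label{s:one}

By Theorem~\ref{t:sep}, the center of $\CA_\eta$ is unramified along every divisor of $\LSi$. By purity of the branch locus, it defines a finite \'etale cover
$$\LS'\to\LSi,$$
whose geometric generic points are the simple eigensheaves. In this section we prove the following, and deduce Theorem~\ref{t:main}.

\ssec{The degree of the cover}

\begin{thm}\label{t:one}
The cover $\LS'\to\LSi$ has degree $1$ over every component.
\end{thm}

\sssec{}

Let $\Pi:=\pi_1(\cG)$, the weight lattice of $G$ modulo its root lattice. Each non-zero element of $\Pi$ is represented by exactly one minuscule dominant weight. We regard $\Pi$ as a local system on $X^\circ$, and write $[\ul\lambda]\in\Pi_\Gamma$ for the class of $\sum\lambda_i$.

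By \cite{He}, $\pi_0(\check Y)=\Pi_\Gamma$. By Corollary~\ref{c:LS}, this set also indexes the components of $\LSi$.

\begin{prop}\label{p:top}
The component of $\LSi$ that receives $Z_{\ul\lambda}$ depends only on $[\ul\lambda]$, and this gives a bijection $\Pi_\Gamma\to\pi_0(\LSi)$. If $\ul\lambda$ contains every minuscule dominant weight, then $\pi_1(Z_{\ul\lambda})$ surjects onto the fundamental group of that component.
\end{prop}

\begin{proof}
Suppose that the Borel reduction of a non-singular local system is generically an oper, and degenerates at a point according to a dominant coweight $\nu$. Then the residue of the oper there is the class of $-\nu-\rho$, which determines $\nu$.

So by (L4), the bundle underlying $\sigma(z)$ has a Borel reduction whose $\check T$-bundle is
\begin{equation}\label{e:T}
P_0\Big(-\sum_i\lambda_i\cdot x_i\Big).
\end{equation}
Here $P_0$ is independent of $\ul\lambda$ and $z$, and each $\lambda_i\cdot x_i$ stands for its $\Gamma$-orbit. (The other convention for Weyl modules replaces every $\lambda_i$ by its dual, which makes no difference.)

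The map from Borel bundles to $\check Y$ is homotopic to the one that passes through $\check T$-bundles. So we may use \eqref{e:T} to compute $Z_{\ul\lambda}\to\check Y$ up to homotopy. The first assertion follows.

By \cite{AB}, the fundamental group of a component of $\check Y$ is $\pi_0$ of the gauge group. The groups $\cG^{\gamma_s}$ are connected, so every gauge transformation is homotopic to one that is trivial near $S$. Since $\pi_2(\cG)=0$, obstruction theory gives a surjection
$$H^1_c(X^\circ,\Pi)=H_1(X^\circ,\Pi)\twoheadrightarrow\pi_1(\check Y).$$

Let $X_\lambda^\circ$ be the preimage of $X^\circ$ in $X_\lambda$. By \eqref{e:T}, moving $x_i$ along a loop $c$ in $X^\circ_{\lambda_i}$ gives the class $\pm c\otimes\lambda_i$. By Sect.~\ref{sss:Z}, all tuples of loops lift to $Z_{\ul\lambda}$, up to homotopy. So it remains to check that
$$\bigoplus_\lambda H_1(X^\circ_\lambda,\mathbb Z)\to H_1(X^\circ,\Pi)$$
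is surjective.

Suppose that $\Gamma$ is cyclic. The image contains the classes coming from $X'$, and the quotient by these is $H_1(\Gamma,\Pi)$. This group is a quotient of $\Pi^\Gamma$, and is reached by loops in $X^\circ_\lambda=X^\circ$ for invariant $\lambda$.

Otherwise $\Gamma=S_3$ and $\Pi=(\mathbb Z/2)^2$. Then the map $\mathbb F_2[\Pi-0]\to\Pi$ has an equivariant section, and surjectivity follows.
\end{proof}

\sssec{Proof of Theorem~\ref{t:one}: the cover is non-empty}

By Proposition~\ref{p:top} and Lemma~\ref{l:irred}, each component contains the eigenvalue $\sigma(z)$ of a generic module. By Proposition~\ref{p:const}(a), $\CW_{\sigma(z)}\neq0$. By Corollary~\ref{c:fiber}, $\LS'$ is non-empty over every component.

\sssec{Proof of Theorem~\ref{t:one}: the cover is connected}

Fix a component. If $Z_{\ul\lambda}$ dominates it, the rule $z\mapsto M_z$ gives a lift $Z_{\ul\lambda}\to\LS'$, after shrinking. By Proposition~\ref{p:const}(b,c), every component of $\LS'$ over ours receives such a lift.

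Let $\ul\lambda$ and $\ul\lambda'$ be two types that occur in this way. By Proposition~\ref{p:top}, $[\ul\lambda]=[\ul\lambda']$. We construct a type $\ul\mu$ such that all bundles $\CV$ of type $\ul\lambda$ or $\ul\lambda'$ are summands of bundles of type $\ul\mu$.

The pairs $(\lambda,x)$ and $(\gamma\lambda,\gamma x)$ define the same bundle, so entries of a list may be changed by elements of $\Gamma$. We may also append a pair of dual weights $(\nu,\nu^*)$, since placing them at one point produces a trivial summand. Using these two operations, we arrange that $\ul\lambda$ and $\ul\lambda'$ have the same sum in $\Pi$.

Let $\ul\mu$ consist of $\ul\lambda$, $\ul\lambda'$, the duals of $\ul\lambda'$, and many copies of each pair $(\nu,\nu^*)$. Placing everything except $\ul\lambda$ at one point produces a trivial summand there. The same holds for $\ul\lambda'$, because $V^\nu\otimes V^{\nu^*}$ is a faithful representation of the adjoint group and contains the trivial one. So $\ul\mu$ has the required property.

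Thus the modules $\CL_b$ of types $\ul\lambda$ and $\ul\lambda'$ are summands of modules of type $\ul\mu$. By Proposition~\ref{p:const}(c), both $Z_{\ul\lambda}$ and $Z_{\ul\lambda'}$ map to the component of $\LS'$ that receives $Z_{\ul\mu}$. So $\LS'$ is connected over our component.

\sssec{Proof of Theorem~\ref{t:one}: the degree}

The map $Z_{\ul\mu}\to\LSi$ lifts to $\LS'$. By Proposition~\ref{p:top}, it is surjective on fundamental groups. Hence the connected cover has degree $1$.

\qed[Theorem~\ref{t:one}]

\ssec{Proof of Theorem~\ref{t:main}}

\sssec{}

Point (a) was deduced from Proposition~\ref{p:gen}.

By Theorem~\ref{t:one} and Corollary~\ref{c:fiber}, for every geometric point $\sigma$ of $\LSi$ the algebra $\CA_\sigma$ is a non-zero matrix algebra, and $\bC_\sigma\simeq\Vect$.

Let $F_\sigma$ be a simple summand of $\CW_\sigma$. It is in degree $0$ and has non-zero fiber at $P$. It is regular holonomic by Lemma~\ref{l:P}(b), and has nilpotent singular support by Lemma~\ref{l:SS}. Every holonomic eigensheaf lies in $\bC_\sigma$, by Proposition~\ref{p:cusp}. This proves (c).

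\sssec{}

For (b), let $\sigma:\Spec R\to\LSi$ be \'etale, with $R$ a domain. The fiber at $P$ is conservative on $\bC_\sigma$, since it is so over every field. By Theorem~\ref{t:ambi}(a), $\CW_\sigma$ is a compact generator, and $\bC_\sigma\simeq\CA_\sigma\on{-mod}$. These equivalences are compatible with base change, and they descend to the equivalence in (b).

It remains to see that $\CA_\sigma$ is Azumaya. The complex $\CW_\sigma$ is coherent, and all its fibers are in degree $0$. By generic freeness, it has no cohomology in positive degrees. So $\CA_\sigma=(\CW_\sigma)_P$ is connective, with all fibers in degree $0$, and hence is a flat $R$-module. Its rank is constant, so its localizations at primes are finite free.

Matrix units at a geometric point therefore lift to the strict henselization, and so to an \'etale neighborhood $\Spec R'$. The resulting map $\on{Mat}_N(R')\to\CA_\sigma\otimes_RR'$ is an isomorphism on all fibers, and hence an isomorphism.

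\qed[Theorem~\ref{t:main}]

\begin{thebibliography}{AGKRRV}

\bibitem[AB]{AB} M.~Atiyah and R.~Bott, {\it The Yang--Mills equations over Riemann surfaces}, Phil. Trans. Roy. Soc. London A {\bf 308} (1983).

\bibitem[AGKRRV]{AGKRRV} D.~Arinkin, D.~Gaitsgory, D.~Kazhdan, S.~Raskin, N.~Rozenblyum and Y.~Varshavsky, {\it The stack of local systems with restricted variation and geometric Langlands theory with nilpotent singular support}, arXiv:2010.01906.

\bibitem[BD1]{BD1} A.~Beilinson and V.~Drinfeld, {\it Quantization of Hitchin's integrable system and Hecke eigensheaves}, manuscript.

\bibitem[BD2]{BD2} A.~Beilinson and V.~Drinfeld, {\it Chiral algebras}, AMS Colloquium Publications {\bf 51} (2004).

\bibitem[Ch]{Ch} L.~Chen, {\it Deligne--Lusztig duality on the moduli stack of bundles}, Represent. Theory {\bf 27} (2023).

\bibitem[DG]{DG} V.~Drinfeld and D.~Gaitsgory, {\it Compact generation of the category of D-modules on the stack of $G$-bundles on a curve}, Cambridge J. Math. {\bf 3} (2015).

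\bibitem[FK]{FK} J.~F{\ae}rgeman and M.~Kj{\ae}rsgaard, {\it Local constancy of the Betti automorphic category over the moduli of curves}, arXiv:2610.12384.

\bibitem[FR]{FR} J.~F{\ae}rgeman and S.~Raskin, {\it Non-vanishing of geometric Whittaker coefficients for reductive groups}, arXiv:2207.02955.

\bibitem[Fr]{Fr} E.~Frenkel, {\it Langlands correspondence for loop groups}, Cambridge University Press (2007).

\bibitem[FS]{FS} E.~Frenkel and M.~Szczesny, {\it Twisted modules over vertex algebras on algebraic curves}, Adv. Math. {\bf 187} (2004).

\bibitem[FT]{FT} E.~Frenkel and C.~Teleman, {\it Geometric Langlands correspondence near opers}, arXiv:1306.0876.

\bibitem[Ga1]{Ga1} D.~Gaitsgory, {\it On a vanishing conjecture appearing in the geometric Langlands correspondence}, Ann. Math. {\bf 160} (2004).

\bibitem[Ga2]{Ga2} D.~Gaitsgory, {\it Outline of the proof of the geometric Langlands conjecture for $GL_2$}, Ast\'erisque {\bf 370} (2015).

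\bibitem[Ga3]{Ga3} D.~Gaitsgory, {\it A ``strange'' functional equation for Eisenstein series and miraculous duality on the moduli stack of bundles}, Ann. Sci. ENS {\bf 50} (2017).

\bibitem[Gi]{Gi} V.~Ginzburg, {\it The global nilpotent variety is Lagrangian}, Duke Math. J. {\bf 109} (2001).

\bibitem[GLC1]{GLC1} D.~Gaitsgory and S.~Raskin, {\it Proof of the geometric Langlands conjecture I: construction of the functor}, arXiv:2405.03599.

\bibitem[GLC2]{GLC2} D.~Arinkin et al., {\it Proof of the geometric Langlands conjecture II: Kac--Moody localization and the FLE}, arXiv:2405.03648.

\bibitem[GLC3]{GLC3} J.~Campbell et al., {\it Proof of the geometric Langlands conjecture III: compatibility with parabolic induction}, arXiv:2409.07051.

\bibitem[GLC4]{GLC4} D.~Arinkin, D.~Beraldo, L.~Chen, J.~F{\ae}rgeman, D.~Gaitsgory, K.~Lin, S.~Raskin and N.~Rozenblyum, {\it Proof of the geometric Langlands conjecture IV: ambidexterity}, arXiv:2409.08670.

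\bibitem[GLC5]{GLC5} D.~Gaitsgory and S.~Raskin, {\it Proof of the geometric Langlands conjecture V: the multiplicity one theorem}, arXiv:2409.09856.

\bibitem[GR]{GR} D.~Gaitsgory and S.~Raskin, {\it Geometric Langlands in positive characteristic from characteristic zero}, arXiv:2508.02237.

\bibitem[He]{He} J.~Heinloth, {\it Uniformization of $\mathcal G$-bundles}, Math. Ann. {\bf 347} (2010).

\bibitem[Ly]{Ly} S.~Lysenko, {\it Geometric Waldspurger periods}, Compositio Math. {\bf 144} (2008).

\bibitem[Mo]{Mo} T.~Mochizuki, {\it Wild harmonic bundles and wild pure twistor $D$-modules}, Ast\'erisque {\bf 340} (2011).

\bibitem[MV]{MV} I.~Mirkovi\'c and K.~Vilonen, {\it Geometric Langlands duality and representations of algebraic groups over commutative rings}, Ann. Math. {\bf 166} (2007).

\bibitem[NY]{NY} D.~Nadler and Z.~Yun, {\it Spectral action in Betti geometric Langlands}, Israel J. Math. {\bf 232} (2019).

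\bibitem[OA1]{OA1} OpenAI, {\it The restricted geometric Langlands equivalence in positive characteristic}, preprint (2026), github.com/openai/math.

\bibitem[OA2]{OA2} OpenAI, {\it Global quantum geometric Langlands at irrational level}, preprint (2026), github.com/openai/math.

\bibitem[Ri]{Ri} R.~W.~Richardson, {\it Conjugacy classes of $n$-tuples in Lie algebras and algebraic groups}, Duke Math. J. {\bf 57} (1988).

\bibitem[Sch]{Sch} S.~Schieder, {\it Geometric Bernstein asymptotics and the Drinfeld--Lafforgue--Vinberg degeneration for arbitrary reductive groups}, preprint (2016).

\bibitem[Zh1]{Zh1} X.~Zhu, {\it The geometric Satake correspondence for ramified groups}, Ann. Sci. ENS {\bf 48} (2015).

\bibitem[Zh2]{Zh2} X.~Zhu, {\it On the coherence conjecture of Pappas and Rapoport}, Ann. Math. {\bf 180} (2014).

\end{thebibliography}

\end{document}
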